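\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\operatorname{E}}
\newcommand{\PP}{\operatorname{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\logit}{\operatorname{logit}}
\newcommand{\expit}{\operatorname{expit}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\mathbf X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\title{Root-$n$ propensity score matching\\ with proportionally many covariates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guarantees for matching on an estimated propensity score have required the estimate to approach the true score. This paper removes that requirement. We add one term to the convex program that defines logistic regression, with no tuning parameter and no sample splitting. Suppose that treatment follows a logistic model and that the $p$ covariates have an unknown smooth, strongly log-concave density. Then, for $p$ up to a constant multiple of $n$, every matching algorithm that works from the resulting score balances each Lipschitz function of the covariates to the order guaranteed by the true score. In particular, caliper matching estimates the treatment effect at rate $n^{-1/2}$ with no outcome model, even though matched subjects stay a constant distance apart on the true score. The ordinary paired $t$ interval is asymptotically valid whenever $p=o(n)$. It remains valid with $p$ proportional to $n$ if $o(n)$ pairs are used. No affinely invariant matching method is consistent once $p\ge n-1$. The proofs rest on an exact formula for the distribution of the covariates given the fitted scores.
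\end{abstract}

\section{Introduction}

An investigator who matches on a propensity score is advised to be generous with covariates (Rubin and Thomas, 1996). She fits the score on the subjects she intends to match, forms pairs, and often goes on to analyze the pairs as she would those of an experiment. The justification she has in mind is the balancing theorem of Rosenbaum and Rubin (1983): treatment and control subjects who share a true score have the same distribution of covariates. But each covariate she adds moves her fitted score further from the true one. How many can she afford?

Hansen (2023) approaches this question through the precision of the fitted index. He constructs a caliper that makes matching \emph{asymptotically exact}, meaning that matched differences on the true index tend uniformly to zero, and deduces that matched effect estimates are consistent. For a logistic index this takes $p=o\{(n/\log n)^{2/3}\}$, and it does not provide a root-$n$ rate or a confidence interval. Limit distributions for matching on estimated scores are available when $p$ is fixed (Abadie and Imbens, 2016; Kormos, van der Pas and van der Vaart, 2023; He and Han, 2024). Matching directly on the covariates is more restricted still, as its bias can reach the size of its standard error at $p=4$ (Jin, 2026).

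More is known about other estimators. With a logistic propensity model and no outcome model, inverse probability weighting has the root-$n$ rate up to $p$ of order $n^{1/2}$, and bias corrections extend this to about $n^{2/3}$ (Su et al., 2023; Lin et al., 2024). Estimators built from high-order $U$-statistics can accommodate bases whose size is within logarithmic factors of $n$ (Liu et al., 2017). When $p$ is proportional to $n$, logistic regression is itself inconsistent (Sur and Cand\`es, 2019), and treatment effects have been studied with the help of outcome models and Gaussian or similarly structured covariates (Yadlowsky, 2022; Celentano and Wainwright, 2023; Chen, Liu and Mukherjee, 2024). None of these methods produces a matched comparison.

We show that a fitted score can balance covariates without being close to the true score. Section~\ref{sec:fit} replaces the logit link by
\[
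\logit\pi-\lambda(\pi-\tfrac12),\qquad \lambda=p\Big/\sum_i\pi_i(1-\pi_i),
\]
and proves a balancing theorem for the resulting in-sample index, Theorem~\ref{thm:balance}. It holds for $p\le\kappa_0n$, with $\kappa_0$ a positive constant, and for every matching algorithm that sees only the index and the treatments. Section~\ref{sec:calipers} shows that calipers far narrower than the error of the index retain a fixed fraction of the sample. It also shows that, when $p$ is proportional to $n$, the matches are not asymptotically exact even on average. Section~\ref{sec:impact} obtains root-$n$ estimation of treatment effects throughout $p\le \kappa_0n$, together with the validity of paired inference, Theorem~\ref{thm:clt}. To our knowledge these are the first root-$n$ results for propensity score matching with growing $p$. The range of $p$ has the best possible order for an affinely invariant method.

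There is a price. We ask that the covariates have a smooth and strongly log-concave density. The density is unknown and may be skewed and dependent, but this is a considerably stronger requirement than Hansen's moment conditions.

\section{Context}

\subsection{Matched comparisons}\label{sec:designs}

For each $n$, let $(X_i,Z_i,Y_i(0),Y_i(1))$, $i\le n$, be independent and identically distributed, with covariates $X_i\in\R^p$, treatment $Z_i\in\{0,1\}$ and observed outcome $Y_i=Y_i(Z_i)$. Both $p$ and the distribution may change with $n$. Let $\bX$ be the matrix with rows $(1,X_i')$. We write $|\cdot|$ for Euclidean and operator norms.

Given a fitted index $\hat s\in\R^n$, a \emph{design} is a vector $\omega\in\R^n$ computed from $\hat s$, $Z$ and possibly independent random numbers. Its entries are nonnegative and sum to $1$ over treated subjects, and are nonpositive and sum to $-1$ over controls. Pair matching, matching with replacement, full matching and subclassification on $\hat s$ all produce designs, whether they are done greedily or optimally. The \emph{discrepancy} of a design is
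\[
\disc(\omega)=\sup\Big\{\sum_i\omega_i\varphi(\hat s_i):\ \varphi\text{ is $1$-Lipschitz}\Big\}.
\]
It can be computed from the data, and if the weights sum to zero within matched sets it is at most the largest spread of $\hat s$ within a set. For $N$ disjoint pairs, written $i\sim j$ with $i$ the treated member, the nonzero weights are $\pm1/N$. Then $|\omega|=(2/N)^{1/2}$ and $\disc(\omega)\le N^{-1}\sum_{i\sim j}|\hat s_i-\hat s_j|$.

\subsection{Strongly log-concave random variables}

Call a distribution on a Euclidean space \emph{$K$-log-concave} if it has a density $e^{-\Phi}$ with $K^{-1}I\preceq\nabla^2\Phi\preceq KI$. The property survives conditioning on an affine subspace and exponential tilting by a linear function. We use three standard facts about such a distribution (Otto and Villani, 2000; Bakry, Gentil and Ledoux, 2014).
\begin{enumerate}
\item[L1.] $\Var g\le K\E|\nabla g|^2$. For $1$-Lipschitz $g$, $\PP(|g-\E g|>x)\le2e^{-x^2/(2K)}$.
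\item[L2.] The covariance matrix lies between $K^{-1}I$ and $KI$. (The lower bound is the Cram\'er--Rao inequality.)
\item[L3.] The quadratic Wasserstein distance $W_2$ to a second distribution, with density $e^{-\Phi_1}$ and expectation $\E_1$, is at most $K(\E_1|\nabla\Phi_1-\nabla\Phi|^2)^{1/2}$.
\end{enumerate}
By L1, joint third cumulants of $1$-Lipschitz functions are bounded in terms of $K$. If two distributions satisfy L1, coupling shows that their means and covariances of $1$-Lipschitz functions differ by at most a constant times $W_2$.

\subsection{Conditions}

Fix $K\ge1$. The conditions below need only hold in some system of affine coordinates for $X$. The investigator does not have to know it, because the fitted index will be the same in all such systems.
\begin{enumerate}
\item[A1.] $\logit\PP(Z=1\mid X)=\beta_0+\beta\cdot X$.
\item[A2.] Given $Z=0$, $X$ has mean zero and a $K$-log-concave density $e^{-V}$. The function $V$ is $C^3$, and $|\nabla^3V[a,b,c]|\le K$ for unit vectors $a,b,c$.
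\item[A3.] $|\beta_0|\le K$ and $K^{-1}\le|\beta|\le K$.
\item[A4.] $2\le p\le\kappa_0n$, where $\kappa_0>0$ is a sufficiently small constant depending only on $K$.
\end{enumerate}
Given A1 and A3, condition A2 holds with a larger $K$ if the unconditional density of $X$ satisfies it. It thus covers Gaussian covariates with any nonsingular covariance, and affine images of independent variables with smooth, strongly log-concave densities. Condition A3 keeps the variance of the true index away from $0$ and $\infty$. There is no sparsity assumption, and propensities need not be bounded away from $0$ and $1$.

Outcomes enter only in Section~\ref{sec:impact}. Write $\mu_z(x)$ and $\sigma_z^2(x)$ for the mean and variance of $Y(z)$ given $X=x$.
\begin{enumerate}
\item[A5.] $(Y(0),Y(1))\perp Z\mid X$, each $\mu_z$ is $K$-Lipschitz, and $\sigma_z^2\le K$.
\item[A6.] $|\nabla^2\mu_z|\le K$, each $\sigma_z^2$ is $K$-Lipschitz and at least $1/K$, and $\E[\{Y(z)-\mu_z(X)\}^4\mid X]\le K$.
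\end{enumerate}
The $\mu_z$ may be nonlinear in all $p$ covariates, and are never estimated. The letters $c$ and $C$ denote positive constants depending only on $K$.

\section{Balance from an imprecise index}\label{sec:fit}

\subsection{A corrected logistic fit}

For $\pi\in[0,1]^n$ put $v_i=\pi_i(1-\pi_i)$ and $\lambda=p/\sum_iv_i$. On the convex set where $\lambda\le1$, define
\[
\Psi(\pi)=-\sum_i\{\pi_i\log\pi_i+(1-\pi_i)\log(1-\pi_i)\}-\frac p2\log\sum_iv_i .
\]
The \emph{corrected fit} $\hat\pi$ maximizes $\Psi$ over this set, subject to $\bX'\pi=\bX'Z$. Maximizing the entropy term alone under this constraint gives ordinary logistic regression.

The program is convex. To see this, let $\bar\pi_i=\pi_i-\frac12$, $w_i=v_i/(1-\lambda v_i)$ and $W=\operatorname{diag}(w)$. Then $-\nabla^2\Psi=W^{-1}-(2\lambda^2/p)\bar\pi\bar\pi'$. Since $w_i\le4v_i/3$, the number $\gamma_0=(2\lambda^2/p)\bar\pi'W\bar\pi$ is at most $2\lambda/3$. Hence $-\nabla^2\Psi$ is positive definite, with inverse
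\begin{equation}\label{eq:J}
J=W+\frac{2\lambda^2}{p(1-\gamma_0)}W\bar\pi\bar\pi'W,\qquad W\preceq J\preceq3W .
\end{equation}
An interior point is therefore the maximizer exactly when, for some $(\hat\beta_0,\hat\beta)$,
\begin{equation}\label{eq:fit}
\bX'(Z-\hat\pi)=0,\qquad \logit\hat\pi_i-\lambda(\hat\pi_i-\tfrac12)=\hat\beta_0+\hat\beta\cdot X_i=:\hat s_i .
\end{equation}
This $\hat s$ is the index on which we match. Call the fit \emph{regular} if the maximizer is interior, $\bX$ has full column rank and $\hat\beta\ne0$.

\begin{prop}\label{prop:exist}
Under A1--A4, with probability tending to one the fit is regular, $\lambda\le Cp/n$, and $|(\hat\beta_0,\hat\beta)-(\beta_0,\beta)|\le C\{(p+\log n)/n\}^{1/2}$.
\end{prop}

Corrections of this form have a history. The term $\lambda(\pi-\frac12)$ is a reaction term of the kind introduced by Thouless, Anderson and Palmer (1977). It resembles the conditional score of Stefanski and Carroll (1987) and the adjustment of Firth (1993), and $\Psi$ resembles the corrected entropy with which Barvinok and Hartigan (2010) count binary solutions of linear equations. What is new here is its effect on matching.

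\subsection{What the fit leaves random}

Split each covariate vector along the \emph{fitted} direction:
\[
u=\hat\beta/|\hat\beta|,\qquad X_i=t_iu+\xi_i,\qquad \xi_i\in u^\perp .
\]
Let $\xi$ and $D$ be the matrices with rows $\xi_i'$ and $d_i'=(1,t_i)$. By \eqref{eq:fit}, $\hat\pi$ also maximizes $\Psi$ subject only to $D'\pi=D'Z$. So $\hat\pi$, $J$, $\theta=(\hat\beta_0,|\hat\beta|)$, $\hat s=D\theta$ and the residuals $r=Z-\hat\pi$ are all functions of $(t,Z)$. Let $\mathcal O$ be the set of $(t,z)$ for which $D$ has rank two and this smaller program has an interior solution with $\theta_2>0$. Let $\delta(\xi'r)\,d\xi$ denote $|r|^{-(p-1)}$ times Lebesgue measure on the subspace $\{\xi\in(u^\perp)^n:\sum_ir_i\xi_i=0\}$.

\begin{prop}\label{prop:exact}
Assume A1 and $p\ge2$, and let $X$ given $Z=0$ have any density $f_0$. On the event that the fit is regular, $(u,t,Z,\xi)$ has distribution
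\begin{multline}\label{eq:exact}
\PP(Z=0)^n\exp\Big\{\sum_iz_i(\beta_0+t_i\,\beta\cdot u)\Big\}\frac{\theta_2^{p-1}}{\det(D'JD)}\\
\times\det(\bX'J\bX)\prod_i f_0(t_iu+\xi_i)\,e^{\hat\pi_i\beta\cdot\xi_i}\ \delta(\xi'r)\,d\xi\,dt\,du,\qquad (t,z)\in\mathcal O,
\end{multline}
where $du$ is surface measure on the unit sphere.
\end{prop}

The important feature of \eqref{eq:exact} is the exponent $\hat\pi_i\beta\cdot\xi_i$. Had $u$ been fixed in advance or fitted on another sample, that exponent would be $z_i\beta\cdot\xi_i$. Treated subjects and controls with a common score would then differ by the part of $\beta$ that $u$ misses. With an in-sample fit they have the same factor, however far $u$ is from the true direction.

The cancellation uses the sufficiency of $\bX'Z$, as does Rosenbaum's (1984) conditional test. The change of variables is of Kac--Rice type. For related uses see Skovgaard (1990), Barber and Janson (2022), Maillard, Ben Arous and Biroli (2020), and Asgari, Montanari and Saeed (2025).

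\subsection{Calibration}

Under A2, let $\nu_{t,b}$ be the distribution on $u^\perp$ with density proportional to $\exp\{-V(tu+y)+b\cdot y\}$. Write $\beta^\perp$ for the projection of $\beta$ on $u^\perp$. Subject $i$'s factor in \eqref{eq:exact} is proportional to $\nu_i=\nu_{t_i,\hat\pi_i\beta^\perp}$; let $m_i$ be its mean.

Treatment can still affect $\xi_i$ through the constraint $\sum r_i\xi_i=0$. If $\rho=\sum_ir_im_i$ is large, the constraint pushes treated subjects one way and controls the other, by about $|\rho|/n$. Now $m_i$ is an unknown and generally nonlinear function of $t_i$. So the residuals must be nearly orthogonal to nonlinear functions of the score, which is to say that the fit must be calibrated.

\begin{prop}\label{prop:calib}
Under A1--A4, $|\rho|=O_P(n^{1/2})$.
\end{prop}

This is where the correction is used. Informally, the integral of \eqref{eq:exact} over $\xi$ varies with $r$ like $|r|^{-(p-1)}$. Changing $z_i$ from $0$ to $1$ adds $1-2\hat\pi_i$ to $|r|^2$, and so contributes about $\lambda(\hat\pi_i-\frac12)$ to the log odds of treatment given the scores. The link in \eqref{eq:fit} anticipates this contribution. The logit link would leave it as an error of order $p/n$.

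\subsection{A balancing theorem for the fitted index}

\begin{theorem}\label{thm:balance}
Assume A1--A4. For any designs $\omega$ based on the corrected index, and any nonrandom $1$-Lipschitz functions $h=h_n$ on $\R^p$,
\[
\Big|\sum_i\omega_ih(X_i)\Big|\le C\disc(\omega)+O_P(1)\,|\omega| .
\]
\end{theorem}

If the design were based on the true index, the Rosenbaum--Rubin theorem would give this same bound. The first term would reflect inexact matching, and the second the chance imbalance found also in experiments. Theorem~\ref{thm:balance} has no further term for estimating the score. The function $h$ may depend on the population; it may, for instance, be a multiple of the true index.

\section{Calipers narrower than the error of the index}\label{sec:calipers}

Theorem~\ref{thm:balance} calls for a caliper of width $n^{-1/2}$ or less. Hansen's caliper, which tracks the precision of the index, is of order $\{(p\log n)/n\}^{1/2}$. We must check that the narrower caliper leaves enough pairs.

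By \emph{caliper matching} we mean any rule that uses $\hat s$ and $Z$ to form as many disjoint treatment--control pairs as possible subject to $|\hat s_i-\hat s_j|\le\delta_n$. Call a pair matching \emph{stable} if there are nonrandom measures, with total mass bounded away from zero, whose bounded-Lipschitz distance to $n^{-1}\sum_{i\sim j}\delta_{\hat s_i}$ tends to zero in probability. Here $\delta_s$ is a point mass at $s$.

\begin{prop}\label{prop:caliper}
Assume A1--A4, $\delta_n\to0$ and $n\delta_n\to\infty$. Caliper matching forms $N\ge cn$ pairs with probability tending to one. If $p=o(n)$, it is stable.
\end{prop}

The balance of these pairs is not explained by their closeness on the true index.

\begin{prop}\label{prop:inexact}
Assume A1--A4 and $\liminf p/n>0$. For any design consisting of $N$ pairs, with $N\to\infty$ in probability,
\[
\PP\Big[N^{-1}\sum_{i\sim j}\{\beta\cdot(X_i-X_j)\}^2\ge cp/n\Big]\to1 .
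\]
\end{prop}

\section{Root-$n$ impact estimation and paired inference}\label{sec:impact}

A design determines an estimate and a target,
\[
\hat\tau=\sum_i\omega_iY_i,\qquad \tau_\omega=\frac12\sum_i|\omega_i|\{\mu_1(X_i)-\mu_0(X_i)\}.
\]
For pairs, $\hat\tau$ is the mean paired difference and $\tau_\omega$ is the average effect over the matched subjects, given their covariates. If the effect is constant, $\tau_\omega$ is that constant. With $h=(\mu_0+\mu_1)/2$,
\begin{equation}\label{eq:decomp}
\hat\tau-\tau_\omega=\sum_i\omega_ih(X_i)+\sum_i\omega_i\{Y_i-\mu_{Z_i}(X_i)\}.
\end{equation}
Given $(\bX,Z)$ the last sum has mean zero and variance at most $K|\omega|^2$. Theorem~\ref{thm:balance} and Proposition~\ref{prop:caliper} therefore give the following.

\begin{corollary}
Under A1--A5, every design satisfies $|\hat\tau-\tau_\omega|\le C\disc(\omega)+O_P(1)|\omega|$. In particular, caliper matching with $n\delta_n\to\infty$ and $\delta_n=O(n^{-1/2})$ has
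\[
\hat\tau-\tau_\omega=O_P(n^{-1/2})\qquad\text{throughout } 2\le p\le\kappa_0n .
\]
\end{corollary}

Taking $h=\mu_0$ gives the same rate for the average effect on the matched treated subjects.

For pairs, let $\widehat{\rm se}^2$ be $N^{-1}$ times the sample variance of the differences $Y_i-Y_j$.

\begin{theorem}\label{thm:clt}
Assume A1--A6. Consider a design of $N$ pairs with $N^{-1/2}\sum_{i\sim j}|\hat s_i-\hat s_j|=o_P(1)$. Suppose that either
\begin{enumerate}
\item[(a)] $p=o(n)$ and the matching is stable, or
\item[(b)] $N\to\infty$ and $N/n\to0$ in probability.
\end{enumerate}
Then there are random variables $\sigma_n\in[c,C]$ such that
\[
N^{1/2}(\hat\tau-\tau_\omega)/\sigma_n\ \stackrel{d}{\to}\ \mathrm N(0,1),\qquad N\,\widehat{\rm se}^2\ge\sigma_n^2-o_P(1).
\]
Consequently the paired $t$ interval covers $\tau_\omega$ with at least its nominal probability in the limit.
\end{theorem}

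Case (a) includes caliper matching with any $n^{-1}\ll\delta_n\ll n^{-1/2}$. The interval can be conservative there, in part because fitting the score reduces variance, as Abadie and Imbens (2016) found for fixed $p$.

Case (b) allows $p$ proportional to $n$ and needs no stability. It also yields intervals of length $O_P(n^{-1/2})$ in that regime. Given a tolerance, there is $\epsilon>0$ such that the interval based on $\lfloor\epsilon n\rfloor$ of these caliper pairs has limiting coverage no more than that tolerance below nominal. Otherwise a diagonal sequence with $\epsilon\to0$ would contradict (b).

The order of the range of $p$ cannot be improved by any method that is affinely invariant in the sense of Rubin and Thomas (1992).

\begin{prop}\label{prop:lower}
Assume A1--A3 and $p\ge n-1$. Let $\omega$ be normalized as in Section~\ref{sec:designs} and computed from $(\bX,Z)$ by any rule that is unchanged by invertible affine maps of the covariates. If $Y(0)=Y(1)=\beta\cdot X$, then $\tau_\omega=0$ but $\hat\tau$ does not tend to $0$ in probability.
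\end{prop}

Several things are not established here. We have not computed $\kappa_0$, and we make no claim about the uncorrected logistic fit. Discrete covariates are excluded, as are matching rules that consult the covariates other than through $\hat s$. When $p$ and $N$ are both proportional to $n$ we prove the root-$n$ rate but no limit law, because our bound on the bias is then of the same order as the standard error.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Abadie, A. and Imbens, G. W. (2016). Matching on the estimated propensity score. \emph{Econometrica} 84, 781--807.
\item Asgari, K., Montanari, A. and Saeed, B. (2025). Local minima of the empirical risk in high dimension: general theorems and convex examples. arXiv:2502.01953.
\item Bakry, D., Gentil, I. and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.
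\item Barber, R. F. and Janson, L. (2022). Testing goodness-of-fit and conditional independence with approximate co-sufficient sampling. \emph{Ann. Statist.} 50, 2514--2544.
\item Barvinok, A. and Hartigan, J. A. (2010). Maximum entropy Gaussian approximations for the number of integer points and volumes of polytopes. \emph{Adv. Appl. Math.} 45, 252--289.
\item Celentano, M. and Wainwright, M. J. (2023). Challenges of the inconsistency regime: novel debiasing methods for missing data models. arXiv:2309.01362.
\item Chatterjee, S. (2007). Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} 138, 305--321.
\item Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.
\item Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 532--569.
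\item Firth, D. (1993). Bias reduction of maximum likelihood estimates. \emph{Biometrika} 80, 27--38.
\item Hansen, B. B. (2023). Matching calipers and the precision of index estimation. arXiv:2301.04109.
\item He, Y. and Han, F. (2024). On propensity score matching with a diverging number of matches. \emph{Biometrika} 111; arXiv:2310.14142.
\item Jin, Y. (2026). When does inexact matching ensure balance and inference without adjustment? arXiv:2610.10873.
\item Kormos, M., van der Pas, S. and van der Vaart, A. (2023). Asymptotics of caliper matching estimators for average treatment effects. arXiv:2304.08373.
\item Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for $Z$-estimators. arXiv:2411.02909.
\item Liu, L., Mukherjee, R., Newey, W. K. and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.
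\item Maillard, A., Ben Arous, G. and Biroli, G. (2020). Landscape complexity for the empirical risk of generalized linear models. arXiv:1912.02143.
\item Otto, F. and Villani, C. (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 361--400.
\item Rosenbaum, P. R. (1984). Conditional permutation tests and the propensity score in observational studies. \emph{J. Amer. Statist. Assoc.} 79, 565--574.
\item Rosenbaum, P. R. and Rubin, D. B. (1983). The central role of the propensity score in observational studies for causal effects. \emph{Biometrika} 70, 41--55.
\item Rubin, D. B. and Thomas, N. (1992). Affinely invariant matching methods with ellipsoidal distributions. \emph{Ann. Statist.} 20, 1079--1093.
\item Rubin, D. B. and Thomas, N. (1996). Matching using estimated propensity scores: relating theory to practice. \emph{Biometrics} 52, 249--264.
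\item Skovgaard, I. M. (1990). On the density of minimum contrast estimators. \emph{Ann. Statist.} 18, 779--789.
\item Stefanski, L. A. and Carroll, R. J. (1987). Conditional scores and optimal scores for generalized linear measurement-error models. \emph{Biometrika} 74, 703--716.
\item Su, F., Mou, W., Ding, P. and Wainwright, M. J. (2023). When is the estimated propensity score better? High-dimensional analysis and bias correction. arXiv:2303.17102.
\item Sur, P. and Cand\`es, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proc. Natl. Acad. Sci.} 116, 14516--14525.
\item Thouless, D. J., Anderson, P. W. and Palmer, R. G. (1977). Solution of `Solvable model of a spin glass'. \emph{Phil. Mag.} 35, 593--601.
\item Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
\item Yadlowsky, S. (2022). Explaining practical differences between treatment effect estimators with high dimensional asymptotics. arXiv:2203.12538.
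\end{list}}

\appendix

\section{Review of mathematical symbols}

Section~\ref{sec:fit} defines $v_i,w_i,\lambda,J,u,t,\xi,d_i,D,\theta,r,\nu_i,m_i$ and $\rho$. We drop the hat from $\hat\pi$, write $\Sigma_i$ for the covariance of $\nu_i$, and write $\nu_ig$ for the mean of $g$ under $\nu_i$. Put
\begin{gather*}
\eta=\frac{(p+\log n)^{1/2}}n,\qquad k_i=1+|t_i|,\qquad u^*=\frac\beta{|\beta|},\qquad t_i^*=u^*\cdot X_i,\qquad\theta^*=(\beta_0,|\beta|),\\
H=D'JD,\qquad\Gamma=\sum_ir_i^2\Sigma_i,\qquad\tilde\ell=-\Gamma^{-1}\rho,\qquad S=(\rho,\ r\cdot\pi).
\end{gather*}
For $\lambda\in[0,1]$, $g_\lambda$ is the inverse of $\pi\mapsto\logit\pi-\lambda(\pi-\frac12)$, and $\expit=g_0$. The Frobenius norm is $|\cdot|_F$, and $\nabla_i$ is the gradient in $\xi_i\in u^\perp$.

Throughout, $n$ is large, so that $\eta\le n^{-1/2}$. A small constant $\varepsilon$ is fixed in the proof of Proposition~\ref{prop:calib}, and $\kappa_0\le\varepsilon$ is chosen after it. Until then, no constant depends on $\varepsilon$. Any random numbers used by the design are conditioned upon along with $(u,t,Z)$.

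By L3, $W_2(\nu_{t,b},\nu_{t',b'})\le C(|t-t'|+|b-b'|)$. So means and covariances of Lipschitz functions under $\nu_{t,b}$ are Lipschitz in $(t,b)$. The mean of $\nu_{t,0}$ averages to zero over the control distribution of $u\cdot X$, whence $|m_i|\le Ck_i$.

\section{Proofs for Section~\ref{sec:fit}}

\subsection{Existence of the fit}

The following lemma contains Proposition~\ref{prop:exist}.

\begin{lemma}\label{lem:crude}
With probability tending to one:
\begin{enumerate}
\item[(i)] $|\bX|\le Cn^{1/2}$, $\max_i|X_i|\le Cn\eta$, and every set of at least $(1-c)n$ rows of $\bX$ has least singular value at least $cn^{1/2}$;
\item[(ii)] the conclusions of Proposition~\ref{prop:exist} hold, and $cI\preceq\bX'J\bX/n\preceq CI$;
\item[(iii)] $|\sum_ir_i\varphi(t_i)|\le Cn^{3/2}\eta$ for all $1$-Lipschitz $\varphi$ with $|\varphi(0)|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The treated density is a linear tilt of $e^{-V}$. So $X$ is a mixture of two $K$-log-concave distributions with bounded means, and $(1,X)$ is sub-gaussian with second moment matrix between $cI$ and $CI$. A matrix of $n'\ge n/2$ such rows has all singular values in $[cn^{1/2},Cn^{1/2}]$, except with probability $2e^{-cn}$, if $\kappa_0$ is small (Vershynin, 2018, Theorem 4.6.1). A union bound over sets of rows, with L1 applied to $|X_i|$, gives (i).

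Let $\pi_i^*$ be the true propensities. The vectors $(Z_i-\pi_i^*)(1,X_i)$ are centered and sub-gaussian, so a net argument gives $|\bX'(Z-\pi^*)|\le Cn^{3/2}\eta$ with probability tending to one. For fixed $\lambda$, the map $b\mapsto\bX'\{g_\lambda(\bX b)-Z\}$ is the gradient of a convex function. Since $|g_\lambda-g_0|\le\lambda/8$, its norm at the true coefficient is at most $Cn(n^{1/2}\eta+\lambda)$. For $b$ within distance $1$ of that coefficient, $|\bX b|^2\le Cn$, so all but a small fraction of the entries of $\bX b$ are bounded. By (i) the Hessian there is at least $cnI$.

Thus for small $\lambda$ the gradient has a zero, continuous in $\lambda$ and within $C(n^{1/2}\eta+\lambda)$ of the truth, at which $\sum v_i\ge cn$. By the intermediate value theorem $\lambda\sum v_i=p$ for some $\lambda\le Cp/n$. This solves \eqref{eq:fit}, and with \eqref{eq:J} it proves (ii).

Write $\varphi(t_i^*)-\varphi(0)$ as the integral of $\varphi'$ from $0$ to $t_i^*$. Then
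\[
\E\sup_\varphi\Big|\sum_i(Z_i-\pi_i^*)\varphi(t_i^*)\Big|\le n^{1/2}\Big\{1+\int\PP(|t_1^*|>|x|)^{1/2}dx\Big\}\le Cn^{1/2}.
\]
By (i) and (ii), $|\pi-\pi^*|+|t-t^*|\le Cn\eta$. Markov's inequality and the Cauchy--Schwarz inequality now give (iii).
\end{proof}

\subsection{The exact distribution}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Fix $z$ and let $x$ be the $n\times p$ covariate matrix. By the implicit function theorem $\mathcal O$ is open and $r$ is smooth on it. Put $F(x,u)=x'r(xu,z)$. It lies in $u^\perp$ because $t'r=0$. For $\bX$ of full rank, \eqref{eq:fit} shows that the fit is regular with direction $u$ exactly when $(xu,z)\in\mathcal O$ and $F(x,u)=0$. There is at most one such $u$.

At such a zero, move $u$ in a direction $y\in u^\perp$. Then $\dot t=\xi y$ and $\dot r=-J(D\dot\theta+\theta_2\xi y)$. Differentiating $D'r=0$ and using $\xi'r=0$ gives $D'\dot r=0$. Hence
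\[
\nabla_uF=-\theta_2\,\xi'(J-JDH^{-1}D'J)\xi,\qquad|\det\nabla_uF|=\theta_2^{p-1}\frac{\det(\bX'J\bX)}{\det H}.
\]
Let $\delta_a$ be a radial approximate identity in dimension $p-1$, and let $\varphi$ be continuous with support in a small neighborhood of such a zero. Integrate $\varphi(x,u)\,\delta_a(F)\,|\det\nabla_uF|$ over $(x,u)$ and let $a\to0$. Integrating first in $u$ gives $\int\varphi(x,u(x))\,dx$. For fixed $u$ and $t$, on the other hand, $F=\xi'r$ is linear in $\xi$, so integrating first in $\xi$ gives $\int\varphi\,|\det\nabla_uF|\,\delta(\xi'r)\,d\xi\,dt\,du$. A partition of unity extends this equality of measures to the whole regular set.

Finally, the density of the data is $\prod_i\PP(Z=0)f_0(x_i)e^{z_i(\beta_0+\beta\cdot x_i)}$, and $\sum z_i\xi_i=\sum\pi_i\xi_i$ when $\xi'r=0$.
\end{proof}

\subsection{A log-concave version of the conditional distribution}

Call $(u,t)$ \emph{typical} if
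\[
|u-u^*|\le\varepsilon,\qquad\sum_ik_i^2\le Cn,\qquad\max_ik_i\le Cn\eta,\qquad\sum_{i:\,k_i\le C}d_id_i'\succeq cnI .
\]
By Lemma~\ref{lem:crude}, the constants can be fixed so that this has probability tending to one. Note that $k_i^2/n=O(k_i\eta)$.

Fix a typical $(u,t)$. For now let $\theta$ range freely over the ball $\Theta=\{|\theta-\theta^*|\le4\varepsilon\}$, on which $\theta_2\ge c$. Let $\pi(\theta)$ solve $\nabla\Psi(\pi)=-D\theta$, that is, $\pi_i=g_\lambda(d_i\cdot\theta)$ with $\lambda\sum v_i=p$. For all $\lambda\in[0,1]$ we have $\sum v_i\ge cn$, so a solution exists; it is unique by concavity. At the solution the $\lambda$-derivative of $\lambda\sum v_i$ is $(1-\gamma_0)\sum v_i\ge cn$. The derivatives of $g_\lambda(s)$ and of $g_\lambda'(s)^{1/2}$ decay exponentially in $|s|$, which offsets any power of $t_i$. It follows that $\lambda$, $\pi_i$ and $w_i^{1/2}$ have bounded first and second derivatives in $\theta$.

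The Jacobian of $\pi(\theta)$ is $JD$, whose rows we write $\nabla\pi_j'$, and $cnI\preceq H\preceq CnI$. Put $B=(W^{-1/2}JW^{-1/2})^{1/2}W^{1/2}$, so that $J=B'B$. By \eqref{eq:J}, the first factor is the identity plus a rank-one matrix, and $B$ and its first two $\theta$-derivatives are bounded in operator norm.

Let $f$ be smooth with compact support in $(0,\infty)$, and equal to $\log$ on an interval $[c_1,C_1]$ to be chosen in Lemma~\ref{lem:TV}. Define
\[
L(\xi)=\tr f(\bX'J\bX/n)=\mathcal F(n^{-1/2}B\bX),\qquad\mathcal F(G)=\tr f(G'G).
\]

\begin{lemma}\label{lem:L}
We have $|\nabla\mathcal F|_F\le Cp^{1/2}$, and the second and third derivatives of $\mathcal F$ are bounded multilinear forms for the Frobenius norm. Moreover
\[
|\nabla^2L|\le C/n,\qquad|\nabla^3L|\le Cn^{-3/2},\qquad|\nabla_iL|\le C(k_i+|\xi_i|)/n .
\]
\end{lemma}

\begin{proof}
The gradient $2Gf'(G'G)$ has bounded singular values and rank at most $p+1$. Let $\tilde G$ be the symmetric matrix with off-diagonal blocks $G$ and $G'$ and zero diagonal blocks. Then $2\mathcal F(G)=\tr\varphi(\tilde G)$, where $\varphi(x)=f(x^2)$. By Duhamel's formula, for $j\ge2$ the $j$th derivative of $\tr e^{\mathrm ix\tilde G}$ in symmetric directions $G_1,\dots,G_j$ is at most $|x|^j\prod_l|G_l|_F$. Fourier inversion of $\varphi$ bounds the derivatives of $\mathcal F$, and hence $\nabla^2L$ and $\nabla^3L$.

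The gradient of $L$ in the $i$th row of $\bX$ is $(2/n)f'(G'G)\bX'Je_i$, where $G=n^{-1/2}B\bX$ and $e_i$ is a coordinate vector. By \eqref{eq:J}, $W\bar\pi=(1-\gamma_0)J\bar\pi$, so $Je_i=w_ie_i+O(1/n)J\bar\pi$. Since $|f'(G'G)\bX'J\bar\pi|=n^{1/2}|f'(G'G)G'B\bar\pi|\le Cn$, the last bound follows.
\end{proof}

Let $r$ also range freely, subject to $\max|r_i|\le1$ and $|r|^2\ge cn$. Set
\begin{gather*}
V_i(y)=V(t_iu+y)-\pi_i\beta\cdot y,\qquad\Phi=\sum_iV_i(\xi_i)-L,\\
\cZ(r,\theta)=\int e^{-\Phi}\,\delta(\xi'r)\,d\xi .
\end{gather*}
The perturbations $h_i$ in the next lemma are zero except in the proof of Theorem~\ref{thm:clt}.

\begin{lemma}\label{lem:one}
Let $\xi$ have distribution proportional to $\exp\{-\Phi+\sum_ih_i(\xi_i)\}\,\delta(\xi'r)\,d\xi$, where $|\nabla h_i|,|\nabla^2h_i|\le\epsilon_i\le1/(4K)$. There is $\ell\in u^\perp$ such that:
\begin{enumerate}
\item[(a)] $|\ell|\le C(|\rho|+\sum_i\epsilon_i)/n+O(\eta)$;
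\item[(b)] the distribution of $\xi_i$ is within $O(\eta)$, in $W_2$, of $\nu_i$ tilted by $\exp\{r_i\ell\cdot y+h_i(y)\}$;
\item[(c)] for $1$-Lipschitz $g$,
\[
\E g(\xi_i)=\nu_ig+\Cov_{\nu_i}(g,\ r_i\ell\cdot y+h_i)+O(\eta+|\ell|^2+\epsilon_i^2);
\]
\item[(d)] for $1$-Lipschitz $g,g_1$ and $i\ne j$, $\Cov\{g(\xi_i),g_1(\xi_j)\}=O(n^{-1/2})$.
\end{enumerate}
The constant $C$ in (a) does not depend on $f$.
\end{lemma}

\begin{proof}
Absorb $-h_i$ into $V_i$ and $\Phi$. By Lemma~\ref{lem:L} the distribution is $2K$-log-concave on its subspace. Integration by parts shows that $\E\nabla\Phi$ is normal to that subspace. So $\E\nabla_j\Phi=r_j\ell$ for all $j$, for some $\ell$.

Fix $i$. Put $a_i=0$ and $a_j=r_j/\sum_{l\ne i}r_l^2$ for $j\ne i$. Then $a\cdot r=1$ and $\max|a_j|\le C/n$. Define
\[
Q_i=\sum_ja_j\nabla_j\Phi,\qquad\cD=\nabla_i-r_i\sum_ja_j\nabla_j,\qquad R=-r_iQ_i-\nabla_iL .
\]
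Then $\E Q_i=\ell$ and $\cD\Phi=\nabla V_i(\xi_i)+R$. The operator $\cD$ moves $\xi_i$ while translating the other rows so as to preserve the constraint. Let a subscript $y$ denote conditioning on $\xi_i=y$. Differentiation under the integral shows that the negative log density of $\xi_i$ has gradient $\nabla V_i(y)+\E_yR$, and that
\begin{equation}\label{eq:diff}
\nabla_y\E_yg=\E_y\cD g-\Cov_y(g,R).
\end{equation}

Both $Q_i$ and $R$ are $Cn^{-1/2}$-Lipschitz in $\xi$. By Lemma~\ref{lem:L},
\begin{equation}\label{eq:DQ}
\cD Q_i=-r_i\sum_ja_j^2\nabla^2V_j+O(n^{-3/2})=O(1/n).
\end{equation}
So \eqref{eq:diff} and L1 show that $y\mapsto\E_yQ_i$ is $(C/n)$-Lipschitz. They also show that $y\mapsto\E_yg_1(\xi_j)$ is $Cn^{-1/2}$-Lipschitz, which gives (d).

It follows that $\E(Q_i\mid\xi_i)-\ell$ has root mean square at most $Cp^{1/2}/n$. By L3 and the bound on $\nabla_iL$, the distance in (b) is $O(\eta+|\E\xi_i|/n)$. Now $|\E\xi_i|$ is at most that distance plus $C(k_i+|\ell|)$, so the distance is $O(\eta+|\ell|/n)$.

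Let $m_i(b)$ be the mean of $\nu_i$ tilted by $\exp\{b\cdot y+h_i(y)\}$. The constraint gives $\sum r_im_i(r_i\ell)=O(n\eta+|\ell|)$. By L2, $\ell\cdot\sum r_i\{m_i(r_i\ell)-m_i(0)\}\ge cn|\ell|^2$. By L3, $|\sum r_im_i(0)|\le|\rho|+C\sum\epsilon_i$. Together these prove (a). As $|\rho|\le Cn$, we get $|\ell|\le C$, and (b) follows. Part (c) is (b) with a Taylor expansion in the tilt, whose remainder is a third cumulant.
\end{proof}

When the $h_i$ vanish, apply (c) to linear $g$ and use $\sum r_i\E\xi_i=0$. This gives
\begin{equation}\label{eq:ell}
\E\xi_i=m_i+O(\eta+|\rho|/n),\qquad\ell=\tilde\ell+O(\eta+|\rho|^2/n^2).
\end{equation}

Now let $\theta$ and $r$ again be the functions of $(t,z)$ given by the fit. Let $\cG$ be the set of $(u,t,z)$ with $(u,t)$ typical, $(t,z)\in\mathcal O$ and $\max(|\theta-\theta^*|,|S|/n)\le3\varepsilon$. Since $r_i^2=v_i+r_i(1-2\pi_i)$ and $\sum r_i=0$,
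\begin{equation}\label{eq:r2}
|r|^2=\sum_iv_i-2\,r\cdot\pi .
\end{equation}
For small $\varepsilon$ this is at least $cn$ on $\cG$. Let $\chi$ be the function of $\max(|\theta-\theta^*|,|S|/n)$ that equals $1$ below $\varepsilon$, equals $0$ above $2\varepsilon$, and is linear in between. Put $\chi=0$ off $\cG$.

Let $\PP^*$ be the measure \eqref{eq:exact}, restricted to $\cG$, with $n^{p+1}e^L$ in place of $\det(\bX'J\bX)$, and normalized to have mass one. Under $\PP^*$, the distribution of $\xi$ given $(u,t,Z)$ is that of Lemma~\ref{lem:one} with $h_i=0$.

\begin{lemma}\label{lem:TV}
The interval $[c_1,C_1]$ can be chosen so that the total variation distance between $\PP$ and $\PP^*$ tends to zero. Also $\PP(\chi=1)\to1$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that the eigenvalues of $\bX'J\bX/n$ lie in $[c_1,C_1]$. Before normalization, $\PP^*=\PP$ on $\cG\cap\mathcal E$. Both $m_i$ and $\pi_i$ are Lipschitz functions of $t_i$, so Lemma~\ref{lem:crude}(iii), applied to their one-dimensional projections, gives $|S|\le Cn^{3/2}\eta$. Thus $\PP(\chi=1,\mathcal E)\to1$ if $\kappa_0$ is small and $[c_1,C_1]$ is wide. It remains to show that $\PP^*(\mathcal E\mid u,t,z)\to1$ uniformly on $\cG$.

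For a unit vector $(y_1,y_2)\in\R^2\times u^\perp$ let $g=n^{-1/2}|B(Dy_1+\xi y_2)|$. By L2 on the subspace, $\Cov(\xi y_2)\succeq c|y_2|^2(I-rr'/|r|^2)$. As $\tr J\ge cn$, we get $\E g^2\ge c|y_2|^2$. By Lemma~\ref{lem:one}, $\sum_i|\E\xi_i|^2\le Cn$, so $c|y_1|-C|y_2|\le(\E g^2)^{1/2}\le C$. Hence $\E g^2\in[c,C]$. For large $n$ these constants do not depend on $f$.

Since $g$ is $Cn^{-1/2}$-Lipschitz, L1 confines it to a fixed compact subinterval of $(0,\infty)$, except with probability $2e^{-cn}$. For small $\kappa_0$, a union bound over a fine net of $e^{Cp}$ unit vectors does the same for all singular values of $n^{-1/2}B\bX$. Choose $[c_1,C_1]$ accordingly.
\end{proof}

\subsection{The odds of treatment given the scores}

\begin{lemma}\label{lem:Z}
For free $(r,\theta)$ as in Lemma~\ref{lem:one}, with $h_i=0$:
\begin{enumerate}
\item[(a)] $\partial\log\cZ/\partial r_i=\ell\cdot\E\xi_i-(p-1)r_i/|r|^2+O(k_i\eta)$.
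\item[(b)] $\nabla_\theta\log\cZ=\sum_j(\beta\cdot\E\xi_j)\nabla\pi_j+\Lambda$, where $\Lambda=\E\nabla_\theta L$. Each of $\Lambda$, $\nabla_\theta\Lambda$ and $\nabla^2_\theta\log\cZ$ is $O(n)$, and $\partial\Lambda/\partial r_i=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Keep the notation of the proof of Lemma~\ref{lem:one}. The shear $\xi_j\mapsto\xi_j-xa_j\xi_i$ preserves volume and carries the constraint for $r$ to the constraint for $r+xe_i$. Differentiating at $x=0$,
\begin{equation}\label{eq:shear}
\frac{\partial\log\cZ}{\partial r_i}=\E(\xi_i\cdot Q_i),\qquad
\frac{\partial\E g}{\partial r_i}=\Cov(g,\xi_i\cdot Q_i)-\E\sum_ja_j\,\xi_i\cdot\nabla_jg .
\end{equation}
As $\E(\xi_i\cdot Q_i)=\ell\cdot\E\xi_i+\tr\Cov(\xi_i,Q_i)$, we must evaluate the trace.

We first show that $\E_yQ_i$ is nearly linear in $y$. Let $g=b\cdot Q_i$ for a unit vector $b$, and let $\varphi(y)=\E_yg$. Applying \eqref{eq:diff} twice,
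\[
\nabla^2\varphi=\E_y\cD^2g-\Cov_y(\cD g,R)-\Cov_y(R,\cD g)-\Cov_y(g,\cD R)+\Cov_y(g,\tilde R\tilde R'),
\]
where $\tilde R=R-\E_yR$. By A2 and Lemma~\ref{lem:L}, $|\cD^2g|\le C\sum|a_j|^3+Cn^{-3/2}|a|\le Cn^{-2}$. Evaluated at unit vectors, $\cD g$ and $\cD R$ are Lipschitz in the rows other than $i$, with constant $C(\sum a_j^4)^{1/2}+Cn^{-3/2}\le Cn^{-3/2}$. So by L1 the first four terms have operator norm $O(n^{-2})$, and hence Frobenius norm $O(n^{-3/2})$.

For the last term we apply L1 to a quadratic form, a device familiar from work on log-concave measures (see Eldan, 2013). For symmetric $G$,
\[
\Var_y(\tilde R'G\tilde R)\le(C/n)\E_y|G\tilde R|^2\le C|G|_F^2/n^2 .
\]
As $\Var_yg\le C/n$, that term also has Frobenius norm $O(n^{-3/2})$. Two more applications of L1 give
\[
\Var\{\varphi(\xi_i)-\xi_i\cdot\E\nabla\varphi(\xi_i)\}\le C\E|\nabla^2\varphi(\xi_i)|_F^2\le Cn^{-3}.
\]

Next, by \eqref{eq:diff} and \eqref{eq:DQ},
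\[
\E\nabla\varphi(\xi_i)=-r_i\Big\{\sum_ja_j^2\E\nabla^2V_j-\E\Cov(Q_i\mid\xi_i)\Big\}b+O(n^{-3/2}).
\]
In the braces, replacing the conditional covariance by the unconditional one costs $O(n^{-2})$. Replacing $a$ by $r/|r|^2$, which is within $C/n$ of it, costs $O(n^{-3/2})$. The result is a symmetric matrix $M$ that does not depend on $i$, with $|M|\le C/n$. Summing over an orthonormal basis of vectors $b$,
\[
\tr\Cov(\xi_i,Q_i)=-r_i\tr\{M\Cov(\xi_i)\}+O(pn^{-3/2}),
\]
and $pn^{-3/2}\le\eta$.

The distribution of $\xi_i$ is within $Ck_i$ of $\nu_{0,0}$ in $W_2$. Couple centered versions $y,y_0$ of the two and use $y'My-y_0'My_0=(y-y_0)'M(y+y_0)$. This gives $\tr\{M\Cov(\xi_i)\}=\mu_*+O(k_ip^{1/2}/n)$, with $\mu_*$ free of $i$. Therefore
\[
\partial\log\cZ/\partial r_i=\ell\cdot\E\xi_i-r_i\mu_*+O(k_i\eta).
\]
To identify $\mu_*$, multiply by $r_i$ and sum. The function $\cZ$ is homogeneous of degree $-(p-1)$ in $r$, and $\sum r_i\E\xi_i=0$. So $\mu_*=(p-1)/|r|^2+O(\eta)$, which proves (a).

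(b) The formula follows by differentiation. Let dots denote derivatives in any unit direction of $\theta$. By Lemma~\ref{lem:L},
\[
|\dot L|+|\ddot L|\le C\{(p/n)^{1/2}|\bX|_F+|\bX|_F^2/n\},\qquad|\nabla\dot L|\le C(1+|\bX|_F/n).
\]
Since $\E|\bX|_F^2\le Cnp$, we have $\E(|\dot L|+|\ddot L|)\le Cp$ and $\E|\nabla\dot L|^2\le C$. Thus $\Var\dot L\le C$, $\Var\dot\Phi\le Cn$ and $|\E\ddot\Phi|\le Cn$. The $O(n)$ bounds follow, as the second derivative of $\log\cZ$ is $\Var\dot\Phi-\E\ddot\Phi$, and $\nabla_\theta\Lambda=\E\nabla_\theta^2L-\Cov(\nabla_\theta L,\nabla_\theta\Phi)$.

Finally, $\E|\xi_i|^2\le Cn$ and $\E|Q_i|^2\le|\ell|^2+Cp/n\le C$. So L1 gives $\Var(\xi_i\cdot Q_i)\le C$. Apply \eqref{eq:shear} with $g=\dot L$ to get $\partial\Lambda/\partial r_i=O(1)$.
\end{proof}

Let $q_i=\PP^*(Z_i=1\mid u,t,(Z_j)_{j\ne i})$. For a function $g$ of $z$, let $\Delta_ig$ be its value at $z_i=1$ less its value at $z_i=0$. The map $\theta\mapsto D'\pi(\theta)$ has derivative $H\succeq cnI$ and second derivative $O(n)$ on $\Theta$, and $\Delta_i(D'z)=d_i$. So, starting from any point of $\cG$,
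\begin{equation}\label{eq:steps}
\Delta_i\theta=H^{-1}d_i+O(k_i^2/n^2),\qquad\Delta_i\pi_j=\nabla\pi_j'H^{-1}d_i+O(k_i^2/n^2)=O(k_i/n).
\end{equation}
Consequently $\Delta_iS$ and $\Delta_i\Gamma$ are $O(k_i)$, $\Delta_i\tilde\ell=O(k_i/n)$, and $\Delta_i\chi=O\{k_i/(\varepsilon n)\}$. In particular, a point with $\chi>0$ stays in $\cG$ when one treatment is changed. For $g$ that vanishes where $\chi$ does, conditioning on everything but $Z_i$ then gives
\begin{equation}\label{eq:stein}
\E^*\{(Z_i-q_i)g\}=\E^*\{q_i(1-q_i)\Delta_ig\}.
\end{equation}

\begin{lemma}\label{lem:flip}
There is a function $A:\cG\to\R^2$ with $|A|\le C$ and the following property. Whenever both values of $z_i$ give points of $\cG$, $\Delta_iA=O(k_i/n)$ and, at either point,
\[
\logit q_i=\logit\pi_i+A\cdot d_i+\tilde\ell\cdot m_i+O\{k_i(\eta+\varepsilon'|S|/n)\},
\]
where $\varepsilon'=p/n+|\beta^\perp|+|S|/n\le C\varepsilon$.
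\end{lemma}

\begin{proof}
By the definition of $\PP^*$,
\[
\logit q_i=(\beta_0,\beta\cdot u)\cdot d_i+(p-1)\Delta_i\log\theta_2-\Delta_i\log\det H+\Delta_i\log\cZ .
\]
Unmarked quantities below are evaluated at $z_i=0$. By \eqref{eq:steps}, the second term is $(p-1)\theta_2^{-1}e_2'H^{-1}d_i+O(k_i^2/n)$, and the third is $O(k_i/n)$. In the fourth we change $\theta$ first and $r$ afterwards.

By Lemma~\ref{lem:Z}(b) and \eqref{eq:ell}, the change in $\theta$ contributes
\[
\Big\{\sum_j(\beta\cdot m_j)\nabla\pi_j+\Lambda\Big\}'H^{-1}d_i+O\{k_i(\eta+|\beta^\perp||\rho|/n)\}.
\]
For the change in $r$, integrate Lemma~\ref{lem:Z}(a) along the segment with increment $\Delta_ir=e_i-\Delta_i\pi$. We have $\sum_jk_j|\Delta_ir_j|\le Ck_i$, and $\tilde\ell$ varies by $O(k_i/n)$ along the segment. By \eqref{eq:ell}, the terms $\ell\cdot\E\xi_j$ and the remainders together contribute
\[
\tilde\ell\cdot m_i-\sum_j(\tilde\ell\cdot m_j)\nabla\pi_j'H^{-1}d_i+O\{k_i(\eta+|\rho|^2/n^2)\}.
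\]
The terms $-(p-1)r_j/|r|^2$ integrate to $-\frac12(p-1)\Delta_i\log|r|^2$. Since $\Delta_i|r|^2=1-2\pi_i-2\,r\cdot\Delta_i\pi+O(k_i^2/n)$, this equals
\[
\frac{p-1}{|r|^2}\Big(\pi_i-\frac12+\sum_jr_j\nabla\pi_j'H^{-1}d_i\Big)+O(k_i^2/n).
\]
By \eqref{eq:r2}, $(p-1)/|r|^2=\lambda+O(1/n+p|S|/n^2)$. By \eqref{eq:fit}, $\lambda(\pi_i-\frac12)=\logit\pi_i-\theta\cdot d_i$. Adding the contributions proves the expansion, with
\[
A=(\beta_0,\beta\cdot u)-\theta+H^{-1}\Big[\frac{p-1}{\theta_2}e_2+\Lambda+\sum_j\Big\{(\beta-\tilde\ell)\cdot m_j+\frac{(p-1)r_j}{|r|^2}\Big\}\nabla\pi_j\Big].
\]
By \eqref{eq:steps} and Lemma~\ref{lem:Z}(b), the bracket is $O(n)$, and both it and $H$ change by $O(k_i)$ with $z_i$. So $|A|\le C$ and $\Delta_iA=O(k_i/n)$. Evaluating the expansion at $z_i=1$ instead changes it by $O(k_i^2/n)$.
\end{proof}

\subsection{Calibration and balance}

\begin{proof}[Proof of Proposition~\ref{prop:calib}]
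We prove the stronger statement
\begin{equation}\label{eq:L2}
\E^*\{\chi^2(|S|^2+n^2|A|^2)\}=O(n),
\end{equation}
which suffices by Lemma~\ref{lem:TV}. The use of \eqref{eq:stein} follows Chatterjee (2007). Put
\[
b_i=A\cdot d_i+\tilde\ell\cdot m_i,\qquad\tilde q_i=\expit(\logit\pi_i+b_i),\qquad\phi_i=(d_i,m_i,\pi_i),
\]
and
\begin{equation}\label{eq:U}
U=\sum_i(Z_i-\tilde q_i)\phi_i=(0,S)-\sum_i(\tilde q_i-\pi_i)\phi_i .
\end{equation}
The inner product of \eqref{eq:U} with $(A,\tilde\ell,0)$ gives
\[
\tilde\ell'\Gamma\tilde\ell+\sum_i(\tilde q_i-\pi_i)b_i\le|U|(|A|+|\tilde\ell|).
\]
Each summand is nonnegative, and is at least $cb_i^2$ when $k_i\le C$. Over these subjects $\sum b_i^2\ge cn|A|^2-Cn|\tilde\ell|^2$, by typicality. As $\Gamma\succeq cnI$, we get $|A|+|\tilde\ell|\le C|U|/n$. Returning to \eqref{eq:U} gives $|S|\le C|U|$.

Next, $|U|\le Cn$, $\Delta_i\tilde q_j=O(k_ik_j/n)$ and $\Delta_i\phi_j=O(k_i/n)$. So $\Delta_iU=O(k_i)$, and $\Delta_i(\chi^2\phi_i\cdot U)=O(k_i^2/\varepsilon)$. By \eqref{eq:stein} and Lemma~\ref{lem:flip},
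\begin{align*}
\E^*\chi^2|U|^2&=\sum_i\E^*\{(Z_i-q_i)\chi^2\phi_i\cdot U\}+\sum_i\E^*\{(q_i-\tilde q_i)\chi^2\phi_i\cdot U\}\\
&\le Cn/\varepsilon+Cn\eta\,(\E^*\chi^2|U|^2)^{1/2}+C\varepsilon\,\E^*\chi^2|U|^2 .
\end{align*}
Now fix $\varepsilon$ small enough that the last coefficient is at most $1/2$. Since $n\eta\le n^{1/2}$, we obtain $\E^*\chi^2|U|^2=O(n)$, and \eqref{eq:L2} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
By Lemma~\ref{lem:TV} we may work under $\PP^*$. Condition on $(u,t,Z)$, which fixes $\omega$. Here and below, a function of $X_i$ is regarded as a function of $\xi_i$. The number $\nu_ih$ is the value at $\hat s_i$ of a $C$-Lipschitz function that is the same for all subjects. So $|\sum\omega_i\nu_ih|\le C\disc(\omega)$.

By Lemma~\ref{lem:one} and Proposition~\ref{prop:calib},
\[
\max_i|\E h(X_i)-\nu_ih|\le C(\eta+|\rho|/n)=O_P(n^{-1/2}),
\]
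while $\sum|\omega_i|\le n^{1/2}|\omega|$. Finally, L1 bounds the conditional variance of $\sum\omega_ih(X_i)$ by $C|\omega|^2$.
\end{proof}

\section{Proofs for Section~\ref{sec:calipers}}

\begin{proof}[Proof of Proposition~\ref{prop:caliper}]
Fix an integer $n_0$. Sort the subjects by $t_i$ and cut them into consecutive blocks of size $n_0$, ignoring the remainder. The blocks depend only on $t$. Let $r_{\mathbf b}$ be the sum of the residuals in block $\mathbf b$.

In $\sum_{\mathbf b}r_{\mathbf b}^2=\sum_{\mathbf b}\sum_{i\in\mathbf b}r_ir_{\mathbf b}$, write $r_i=(Z_i-q_i)+(q_i-\pi_i)$. We have $|\Delta_i(\chi^2r_{\mathbf b})|\le1+o(1)$. Also $\E^*\chi^2\sum_i|q_i-\pi_i|=O(n^{1/2})$, by Lemma~\ref{lem:flip} and \eqref{eq:L2}. So \eqref{eq:stein} gives $\E^*\chi^2\sum r_{\mathbf b}^2\le n$ for large $n$, whence $\E^*\chi\sum|r_{\mathbf b}|\le n/n_0^{1/2}$.

A block whose scores span at most $\delta_n$ supplies at least $\sum_{i\in\mathbf b}\min(\pi_i,1-\pi_i)-|r_{\mathbf b}|$ pairs. For any $x$, at most $2x/\delta_n+2=o(n)$ wider blocks meet $[-x,x]$, and at most $Cn/x^2$ scores lie outside that interval. Letting $x$ and $n_0$ be large,
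\begin{equation}\label{eq:N}
N\ge\sum_i\min(\pi_i,1-\pi_i)-o_P(n).
\end{equation}
The sum is at least $cn$, which proves the first claim.

Now let $p=o(n)$, and let $P_n$ be the distribution of the true index. By tightness it suffices to consider subsequences along which $P_n$ has a weak limit $P_\infty$. Lemma~\ref{lem:crude} shows that $\hat s$ converges to the true index in empirical mean square. So the empirical measures of treated and control scores, each divided by $n$, converge in probability to $\expit(s)\,dP_\infty$ and $\{1-\expit(s)\}\,dP_\infty$. Because $\delta_n\to0$, any limit of $n^{-1}\sum_{i\sim j}\delta_{\hat s_i}$ is dominated by both measures, and hence by their minimum. By \eqref{eq:N} it has at least the mass of that minimum, so it equals it. Thus the matching is stable, with measures $\min(\expit,1-\expit)\,dP_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inexact}]
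Let $\xi_i^*=X_i-t_i^*u^*$. For $(\theta,\lambda)\in\Theta\times[0,1]$ put
\[
G(\theta,\lambda)=\sum_i\{Z_i-g_\lambda(\theta_1+\theta_2t_i^*)\}\xi_i^* .
\]
Given $(t^*,Z)$, the $\xi_i^*$ are independent and $K$-log-concave. With probability tending to one, their coefficients have sum of squares at least $cn$. So for fixed $(\theta,\lambda)$, L1 and L2 give $|G|\ge c(np)^{1/2}$ with probability tending to one. By Lemma~\ref{lem:crude}(i), $G$ is $Cn$-Lipschitz. A net of bounded size therefore makes the lower bound uniform in $(\theta,\lambda)$.

At the fitted $(\theta,\lambda)$, replacing $t^*$ by $t$ makes $G$ vanish, so $|G|\le Cn|u-u^*|$. Since $u$ is near $u^*$, it follows that $|\beta^\perp|\ge c|u-u^*|\ge c(p/n)^{1/2}$.

Now condition on $(u,t,Z)$ under $\PP^*$. By L2 on the subspace, each paired difference $\beta\cdot(X_i-X_j)$ has variance at least $c|\beta^\perp|^2$. The norm of the vector of these differences is $2^{1/2}|\beta^\perp|$-Lipschitz in $\xi$. By L1 it exceeds $cN^{1/2}|\beta^\perp|$ with probability tending to one.
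\end{proof}

\section{Proofs for Section~\ref{sec:impact}}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
We work under $\PP^*$, with outcomes drawn from their conditional distribution given $(\bX,Z)$. In both cases $N\to\infty$ and $N^{1/2}\eta\to0$ in probability. Let $T_1$ and $T_2$ be $N^{1/2}$ times the two sums in \eqref{eq:decomp}. Define
\begin{gather*}
s_1^2=N\sum_i\omega_i^2\Var_{\nu_i}h,\qquad s_2^2=N\sum_i\omega_i^2\,\nu_i\sigma^2_{Z_i},\\
\gamma=N^{1/2}\sum_i\omega_ir_i\Cov_{\nu_i}(y,h).
\end{gather*}
Then $s_1\le C$, $c\le s_2\le C$ and $|\gamma|\le CN^{1/2}$.

\paragraph{The distribution given the design.}
Condition on $(u,t,Z)$ and tilt by $e^{xT_1}$, with $x$ in a bounded interval. Lemma~\ref{lem:one} applies with $h_i=xN^{1/2}\omega_ih$. Part (a) and Proposition~\ref{prop:calib} give $\ell=O_P(n^{-1/2})$. Part (c) for linear $g$, with the constraint, gives $\ell=-\Gamma^{-1}(\rho+x\gamma)+O_P(\eta)$. The discrepancy assumption gives $N^{1/2}\sum\omega_i\nu_ih=o_P(1)$. So by part (c) for $g=h$, uniformly in $x$,
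\[
\frac d{dx}\log\E e^{xT_1}=-\gamma'\Gamma^{-1}\rho+x(s_1^2-\gamma'\Gamma^{-1}\gamma)+o_P(1).
\]
Both coefficients are $O_P(1)$, and by convexity the second is at least $-o_P(1)$. By the continuity theorem for moment generating functions, applied along subsequences, $T_1$ is conditionally asymptotically normal with these coefficients as mean and variance.

Given $(\bX,Z)$, Lyapunov's theorem applies to $T_2$. Its variance $N\sum\omega_i^2\sigma_{Z_i}^2(X_i)$ is $s_2^2+o_P(1)$, by L1 and Lemma~\ref{lem:one}. Therefore
\begin{multline}\label{eq:cf}
\E^*\{e^{\mathrm ix(T_1+T_2)}\mid u,t,Z\}\\
=\exp\{-\mathrm ix\gamma'\Gamma^{-1}\rho-\tfrac12x^2(s_1^2+s_2^2-\gamma'\Gamma^{-1}\gamma)\}+o_P(1).
\end{multline}
In case (b), $\gamma=o_P(n^{1/2})$, so both terms involving $\gamma$ vanish. The limit law then holds with $\sigma_n^2=s_1^2+s_2^2$.

\paragraph{Case (a).}
Here we need the distribution of $\bar\rho=n^{-1/2}\rho$ given $(u,t)$. Let a superscript $\circ$ mark quantities computed with $\expit(\theta^*\cdot d_i)$ in place of $\pi_i$ and $\nu_{t_i,0}$ in place of $\nu_i$. These depend only on $(u,t)$. Put
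\begin{gather*}
P=\Big(\sum v_i^\circ m_i^\circ d_i'\Big)\Big(\sum v_i^\circ d_id_i'\Big)^{-1},\qquad\tilde m_i=m_i-Pd_i,\qquad\tilde m_i^\circ=m_i^\circ-Pd_i,\\
\Gamma_0=n^{-1}\sum v_i^\circ\Sigma_i^\circ,\qquad\Gamma_1=n^{-1}\sum v_i^\circ\tilde m_i^\circ\tilde m_i^{\circ\prime}.
\end{gather*}
Then $\rho=\sum r_i\tilde m_i$, $\sum v_i^\circ\tilde m_i^\circ d_i'=0$, $cI\preceq\Gamma_0\preceq CI$ and $0\preceq\Gamma_1\preceq CI$.

By Lemma~\ref{lem:crude}, $\theta-\theta^*$, $\beta^\perp$, $\lambda$ and $\varepsilon'$ tend to zero in probability. Lemma~\ref{lem:crude}(iii) and the identity $r_i^2=v_i+r_i(1-2\pi_i)$ give $|\Gamma/n-\Gamma_0|=o_P(1)$. By \eqref{eq:steps}, and because $|\Delta_im_j|\le C|\beta^\perp|k_i/n$,
\[
\Delta_i\rho=\tilde m_i^\circ+o_P(1)k_i
\]
uniformly in $i$. Lemma~\ref{lem:flip} and \eqref{eq:L2} give $\logit q_i=\theta^*\cdot d_i+o_P(1)k_i$. As $|\theta^*\cdot d_i|\ge ck_i-C$, it follows that $q_i(1-q_i)=v_i^\circ+o_P(1)$ uniformly in $i$, and likewise for $v_i$. All these $o_P(1)$ factors are bounded, so they also vanish in mean square. Note too that $n^{-3/2}\sum k_i^3\le Cn^{1/2}\eta\to0$.

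Let $\zeta$ be a bounded function of $(u,t)$ with values in $u^\perp$, and put $g=\chi^2\exp(\mathrm ix\,\zeta\cdot\bar\rho)$. Split $r_i=(Z_i-q_i)+(q_i-\pi_i)$ in $\bar\rho$. By \eqref{eq:stein}, applied conditionally, and Taylor expansion of $g$,
\[
\E^*\Big\{n^{-1/2}\sum_i(Z_i-q_i)\tilde m_i\,g\ \Big|\ u,t\Big\}=\mathrm ix\,\Gamma_1\zeta\,\E^*(g\mid u,t)+o(1).
\]
Here and in the next displays, $o(1)$ is in mean norm and is uniform for bounded $x$. By Lemma~\ref{lem:flip},
\[
q_i-\pi_i=v_i(A\cdot d_i+\tilde\ell\cdot m_i)+O\{k_i(\eta+\varepsilon'|S|/n)+k_i^2(|A|+|S|/n)^2\}.
\]
Multiply by $n^{-1/2}\tilde m_ig$ and sum. By \eqref{eq:L2} the remainders contribute $o(1)$. So does the term in $A$, because $\sum v_i^\circ\tilde m_i^\circ d_i'=0$. This leaves
\[
n^{-1/2}\sum_i(q_i-\pi_i)\tilde m_i\,g=-\Gamma_1\Gamma_0^{-1}\bar\rho\,g+o(1).
\]
Combining the two parts,
\[
\E^*(\bar\rho g\mid u,t)=\mathrm ix\,\Omega\zeta\,\E^*(g\mid u,t)+o(1),\qquad\Omega=\Gamma_0-\Gamma_0(\Gamma_0+\Gamma_1)^{-1}\Gamma_0 .
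\]
So $\psi(x)=\E^*(g\mid u,t)$ satisfies $\psi'(x)=-x\,\zeta'\Omega\zeta\,\psi(x)+o(1)$ and $\psi(0)=1+o(1)$. Hence $\psi(x)=\exp(-x^2\zeta'\Omega\zeta/2)+o(1)$.

Within a pair, $r_i-r_j=1+O(|\hat s_i-\hat s_j|)$. Thus, up to $o_P(1)$, each of $s_1^2$, $s_2^2$ and $N^{-1/2}\gamma$ is the average over pairs of a bounded Lipschitz function of $\hat s_i$, and that function depends on the data only through $u$. By stability, $s_1^2$, $s_2^2$ and $n^{-1/2}\gamma$ are therefore within $o_P(1)$ of bounded functions $\bar s_1^2$, $\bar s_2^2$ and $\bar\gamma$ of $u$. Average \eqref{eq:cf} given $(u,t)$, taking $\zeta=-\Gamma_0^{-1}\bar\gamma$. The limit law follows, with
\[
\sigma_n^2=\bar s_1^2+\bar s_2^2-\bar\gamma'(\Gamma_0+\Gamma_1)^{-1}\bar\gamma .
\]
Up to $o_P(1)$, this lies between $s_2^2$ and $s_1^2+s_2^2$.

\paragraph{The standard error.}
It remains to show that $N\widehat{\rm se}^2\ge s_1^2+s_2^2-o_P(1)$. Condition on $(u,t,Z)$. Write the vector of paired outcome differences as $y_0+\tilde y$, where $y_0$ is its conditional mean. By L1 and A5, $|\Cov\tilde y|\le C$. So the projection of $\tilde y$ on the span of $y_0$ and the constant vector has squared norm $O_P(1)$. Projecting out that span can only reduce the centered sum of squares, which is therefore at least $|\tilde y|^2-O_P(1)$. By L1 and the fourth moment bound, $\Var(|\tilde y|^2)=O(N)$.

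By Lemma~\ref{lem:one}(b) and (d), the pair $i\sim j$ contributes to $\E|\tilde y|^2$ the amount
\[
\Var_{\nu_i}\mu_1+\Var_{\nu_j}\mu_0+\nu_i\sigma_1^2+\nu_j\sigma_0^2+O_P(n^{-1/2}),
\]
uniformly over pairs. Under any one distribution, $\Var\mu_1+\Var\mu_0\ge2\Var h$. Exchanging $\nu_i$ with $\nu_j$ changes these variances by $O(|\hat s_i-\hat s_j|)$. Averaging over pairs gives $N^{-1}\E|\tilde y|^2\ge s_1^2+s_2^2-o_P(1)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Almost surely $X_1,\dots,X_n$ are affinely independent, and any two such configurations differ by an invertible affine map. So $\omega$ is independent of the covariates given $Z$. Hence, by L2 applied to linear tilts of $e^{-V}$,
\[
\E(\hat\tau\mid Z,\omega)=\beta\cdot\{\E(X\mid Z=1)-\E(X\mid Z=0)\}\ge|\beta|^2/K\ge K^{-3}.
\]
Since $\sum|\omega_i|=2$, the second moment of $\hat\tau$ is bounded. Convergence to zero in probability would thus force $\E\hat\tau\to0$, a contradiction.
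\end{proof}

\end{document}
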